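\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{defn*}{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{Dynamical simplices and free minimal actions of countable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
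For every countably infinite group $\Gamma$, we determine which dynamical simplices on a Cantor space are the set of invariant measures of a free minimal action of $\Gamma$. There are only two obstructions: a divisibility condition caused by torsion and, when $\Gamma$ has property (T), closedness of the extreme boundary. This extends a theorem of Ibarluc\'ia and Melleray (the case $\Gamma=\Z$). For amenable $\Gamma$ it yields a characterization of all sets of invariant measures of free minimal Cantor actions.
\end{abstract}
\maketitle

\section{Introduction}
Minimal actions of $\Z^d$ on a Cantor space $X$ are classified up to orbit equivalence by their invariant measures \cite{GPS,GMPS}. We study the range of this invariant for an arbitrary countably infinite group $\Gamma$. Which sets $K$ of probability measures on $X$ consist of exactly the invariant measures of a free minimal action of $\Gamma$?

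The answer is known for $\Gamma=\Z$. One calls $K$ \emph{good} if, whenever clopen sets $A,B$ satisfy $\mu(A)<\mu(B)$ throughout $K$, some clopen subset of $B$ has the same measure as $A$ throughout $K$. A \emph{dynamical simplex} is a nonempty, compact, convex, good set of atomless probability measures with full support. The next theorem extends results of Akin \cite{Akin} and Dahl \cite{Dahl}. It was first proved with an extra condition, approximate divisibility, which Melleray then showed to be automatic; see \cite{Glasner} for another proof.

\begin{theorem*}[Ibarluc\'ia--Melleray \cite{IM}, Melleray \cite{Mel}]
The sets of invariant measures of minimal homeomorphisms of $X$ are precisely the dynamical simplices.
\end{theorem*}

One half of this statement was recently extended to all amenable groups.

\begin{theorem*}[Glasner--Liu \cite{GL}]
The invariant measures of a minimal action of a countably infinite amenable group on $X$ form a dynamical simplex.
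\end{theorem*}

The other half has mostly been studied up to affine homeomorphism. Every metrizable Choquet simplex is realized by a minimal Cantor action of $\Gamma$ when $\Gamma$ is $\Z$ \cite{Dow} and, more generally, when $\Gamma$ is amenable and either residually finite \cite{CP} or congruent monotileable \cite{CC}. For concrete sets of measures, Cortez and Petite \cite{CP} showed that those coming from Toeplitz $\Z$-subshifts are realized by $\Z^d$. For arbitrary $\Gamma$, Elek \cite{Elek} constructed free minimal actions with at least one, and with several, invariant measures.

Property (T) imposes a restriction. Recall that a simplex is \emph{Bauer} if its set of extreme points is closed.

\begin{theorem*}[Glasner--Weiss \cite{GW97}]
If $\Gamma$ has property (T), then the invariant measures of any action of $\Gamma$ on a compact metrizable space form a Bauer simplex, provided that there are any. If $\Gamma$ does not have property (T), then the ergodic measures are dense among the invariant measures on $\{0,1\}^\Gamma$.
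\end{theorem*}

Freeness imposes a second one: a finite subgroup of order $n$ has a clopen fundamental domain, whose measure must be $1/n$. The following group records all restrictions of this kind.

\begin{defn*}
Let $R(\Gamma)$ be the group of all $c\in\R$ such that, for every free action of $\Gamma$ on a Cantor space $Y$, some $f\in C(Y,\Z)$ has integral $c$ for all invariant probability measures.
\end{defn*}

We will see that $\Z\subseteq R(\Gamma)\subseteq\Q$, and that the primes occurring in denominators are exactly the prime orders of elements of $\Gamma$. In particular $R(\Gamma)=\Z$ if $\Gamma$ is torsion-free. However, $R(\Gamma)$ is not determined by the finite subgroups (Example~\ref{e:heis}). Here is our main result.

\begin{theorem}\label{t:main}
Let $\Gamma$ be a countably infinite group and $K$ a dynamical simplex on $X$. There is a free minimal action of $\Gamma$ on $X$ whose set of invariant measures is $K$ if, and only if, the following two conditions hold.
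\begin{enumerate}
\item[(a)] For each positive integer $n$ with $1/n\in R(\Gamma)$, some clopen set has measure $1/n$ for all $\mu\in K$.
\item[(b)] If $\Gamma$ has property (T), then $K$ is Bauer.
\end{enumerate}
\end{theorem}

Combined with the theorem of Glasner and Liu, this gives a full answer for amenable groups, since infinite amenable groups do not have property (T).

\begin{cor}
If $\Gamma$ is amenable, the sets of invariant measures of free minimal actions of $\Gamma$ on $X$ are precisely the dynamical simplices satisfying \textup{(a)}. If $\Gamma$ is also torsion-free, they are the same as for $\Z$.
\end{cor}

The construction in \cite[Section 4]{Mel} realizes any metrizable Choquet simplex as a dynamical simplex having, for every $n$, a clopen set of constant measure $1/n$. So we also obtain the solution of the abstract problem.

\begin{cor}
A metrizable Choquet simplex is affinely homeomorphic to the set of invariant measures of a free minimal Cantor action of $\Gamma$ if and only if it is Bauer or $\Gamma$ does not have property (T). In particular, every countably infinite group has a free, minimal, uniquely ergodic Cantor action.
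\end{cor}

Minimal Cantor actions of $\Z$ and $\Z^d$ with the same invariant measures are orbit equivalent \cite{GMPS}. Hence the next corollary, which settles for $\Z^d$ a problem mentioned in \cite{CP}.

\begin{cor}
For every $d\geq1$, every minimal homeomorphism of $X$ is orbit equivalent to a free minimal action of $\Z^d$.
\end{cor}

The proof has two parts. We first build a free action, with no regard for minimality or for the values of the measures, whose simplex is affinely homeomorphic to $K$. This action then guides an inverse limit construction in which the measure of each clopen set is fixed exactly at a finite stage. The stages are spaces of colourings, subject to constraints that exclude unwanted measures. As in Weiss's work on minimal models \cite{Weiss}, minimality comes from planting finite patterns at sparse locations. We use the same patterns to correct the measures. The constraints create no arithmetic obstruction because they are convex, so that the Euler characteristic supplies an integer-valued invariant signed measure.

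\section{Background and notations}
A \emph{$\Gamma$-space} is a nonempty compact metrizable space on which $\Gamma$ acts by homeomorphisms. A \emph{map} between $\Gamma$-spaces is continuous and equivariant. We write $\cM(Y)$ for the set of invariant probability measures on $Y$, and put $\hat f(\mu)=\int f\,d\mu$ and $\hat A(\mu)=\mu(A)$. The space of continuous affine functions on $K$ is $\Aff(K)$; inequalities between its elements, strict or not, hold pointwise. An \emph{algebra} is a finite algebra of clopen sets. The restriction of a measure to an algebra is viewed as a vector indexed by the atoms, with the $\ell^1$ norm.

Given a finite $S\subseteq\Gamma$, a \emph{flow} is a family $\psi=(\psi_s)_{s\in S}$ of real functions. We set $\nabla_sf=f-f\circ s$ and $\dv\psi=\sum_s(\psi_s-\psi_s\circ s^{-1})$, so that for every invariant measure
\begin{equation}\label{eq:parts}
\int f\dv\psi=\sum_s\int\psi_s\nabla_sf .
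\end{equation}
The Hahn--Banach theorem gives the following, for any action on a compact Hausdorff space and any continuous $f$:
\begin{equation}\label{eq:HB}
\text{if $\hat f<0$ on $\cM(Y)$, then $f<\dv\psi$ for some continuous flow $\psi$.}
\end{equation}
This includes the case $\cM(Y)=\emptyset$.

The action on a product $A^\Gamma$ is $(gx)(h)=x(hg)$, and elements of $\Gamma$ are then called \emph{sites}. A \emph{window} of a function or an algebra is a finite set of sites, containing $1$, that determines it. A set $B$ is \emph{$F$-separated} if the sets $gB$, $g\in F$, are pairwise disjoint.

Fix a Cantor set $\cC$. Let $J=(\Gamma\setminus\{1\})\times\N$, and let $s_j$ be the first component of $j\in J$. We define
$$\Omega=\{x\in(\cC\times\{1,\dots,7\}^J)^\Gamma: x_j(g)\neq x_j(s_jg)\text{ for all }j\in J,\ g\in\Gamma\}.$$
We call the $x_j$ \emph{colour coordinates}, the sites $s_j^{\pm1}g$ \emph{neighbours} of $g$, and the $\cC$-coordinate \emph{free}. The action on $\Omega$ is free. Both $\Omega\times\Omega$ and $\Omega\times A^\Gamma$, for finite $A$, are isomorphic to $\Omega$ by maps acting site by site.

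\begin{prop}\label{p:greedy}
Let $Y$ be a free zero-dimensional $\Gamma$-space.
\begin{enumerate}
\item For each finite $F\ni1$, the space $Y$ has a partition into $F$-separated clopen sets, and an $F$-separated clopen subset $B$ with $F^{-1}FB=Y$.
\item Let $s\ne1$. A continuous $7$-colouring of a clopen set which never gives $y$ and $sy$ the same colour extends to such a colouring of $Y$. This remains true if four colours, depending continuously on the point, are forbidden at each new point.
\item There is a map $Y\to\Omega$.
\end{enumerate}
\end{prop}
\begin{proof}
The partition exists by freeness and compactness. To get $B$, go through its pieces, adding each time the points outside $F^{-1}FB'$, where $B'$ is the set built so far. For (2), colour the pieces of a $\{1,s\}$-separated partition in turn; at most six colours are excluded at any point. Item (3) follows from (2).
\end{proof}

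\begin{defn}
Let $G$ be an abelian group. A \emph{$G$-charge} on a zero-dimensional $\Gamma$-space $Y$ is a $\Gamma$-invariant homomorphism $\theta\colon C(Y,\Z)\to G$. Its \emph{mass} is $\theta(1)$.
\end{defn}

Charges can be pushed forward by maps. We can form the product of two real charges, or of any charge with a $\Z$-charge.

\begin{example}\label{e:coind}
For $s\neq1$ of finite order $n$, let $s$ act by translation on $Y_s=\Z/n$, and give each point weight $1/n$. For $s$ of infinite order, let it act by translation on $Y_s=\Z/2\sqcup\Z/3$, with weight $-1$ on the points of $\Z/2$ and $1$ on those of $\Z/3$. The coinduced space $\{y\in Y_s^\Gamma:y(sg)=sy(g)\text{ for all }g\}$ is a product of copies of $Y_s$ on which $s$ has no fixed point. The product of these spaces over all $s$ is free. Multiplying weights gives a charge of mass $1$ on it, with values in $\Z[1/n:n\text{ the order of a torsion element}]$. Uniform weights give an invariant probability measure. In particular $\cM(\Omega)\neq\emptyset$.
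\end{example}

The next proposition is a continuous form of the Ab\'ert--Weiss theorem \cite{AW}; see \cite{Ber} for related results. We prove it by the method of conditional expectations.

\begin{prop}\label{p:AW}
Let $Y$ be a free zero-dimensional $\Gamma$-space, $\upsilon$ the uniform measure on a finite set $A$, $\cA$ an algebra on $Y\times A^\Gamma$, and $\eps>0$. There is a map $\tau\colon Y\to A^\Gamma$ such that $(\id,\tau)_*\mu$ and $\mu\otimes\upsilon^\Gamma$ are $\eps$-close on $\cA$ for all $\mu\in\cM(Y)$.
\end{prop}
\begin{proof}
Let $e(y,\xi)$ be locally constant and depend on $\xi$ through a window $F$. We first find $\tau$ with $\int e(y,\tau y)\,d\mu\le\int e\,d(\mu\otimes\upsilon^\Gamma)$ for all $\mu$. Partition $Y$ into $F^{-1}$-separated clopen sets $B_i$. We define $t\colon Y\to A$ on each $B_i$ in turn, and then put $\tau(y)(g)=t(gy)$.

Let $e_i(y)$ be the expectation of $e(y,\xi)$ when $\xi(g)=t(gy)$ for $gy\in B_1\cup\dots\cup B_i$ and the other labels are independent and uniform. For $b\in B_{i+1}$ and $a\in A$, let $\Delta(b,a)$ be the sum over $g\in F$ of the change in $e_i(g^{-1}b)$ caused by conditioning on $\xi(g)=a$. Its mean over $a$ is zero. Let $t(b)$ be the first $a$ with $\Delta(b,a)\le0$. Then $t$ is continuous and, by separation and invariance,
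$$\int(e_{i+1}-e_i)\,d\mu=\int_{B_{i+1}}\Delta(b,t(b))\,d\mu\le0 .$$

Now let $f$ range over the indicators of the atoms of $\cA$, and put $\bar f(y)=\int f(y,\cdot)\,d\upsilon^\Gamma$. Choose $g_1,\dots,g_n$ such that the functions $f\circ g_l$, for different $l$, depend on disjoint sets of labels. Apply the above to $e=\sum_f(\frac1n\sum_l(f-\bar f)\circ g_l)^2$. Its expectation given $y$ is $O(1/n)$, so the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{prop}\label{p:divide}
Let $Y$ be a free zero-dimensional $\Gamma$-space, $A\subseteq Y$ clopen, and $a\in\Aff(\cM(Y))$ with $0\le a\le\hat A$. Then $a$ is a uniform limit of functions $\hat C$ with $C\subseteq A$ clopen.
\end{prop}
\begin{proof}
A continuous linear functional on $\Aff(\cM(Y))$ is given by an invariant signed measure $\theta=\theta^+-\theta^-$. Its supremum on the convex set $\{\hat u:u\in C(Y),\ 0\le u\le1_A\}$ is $\theta^+(A)\ge\theta(a)$. So $a$ is in the closure of this set. We may take $u$ with values in $\frac1k\Z$. Then $C=\{y:\tau(y)(1)\le ku(y)\}$ works, for $\tau\colon Y\to\{1,\dots,k\}^\Gamma$ given by Proposition~\ref{p:AW}.
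\end{proof}

For a dynamical simplex $K$ on $X$, put $H(K)=\{\hat f:f\in C(X,\Z)\}\subseteq\Aff(K)$. The following facts are well known (see \cite{GW95,Glasner}).

\begin{prop}\label{p:scale}
A dynamical simplex $K$ is a metrizable Choquet simplex, and $H(K)$ is dense in $\Aff(K)$. If $A$ is clopen and $\hat A$ is a sum of strictly positive $h_i\in H(K)$, then $A$ has a clopen partition with $\hat A_i=h_i$.
\end{prop}
\begin{proof}
By \cite{IM,Mel}, $K$ is the simplex of a minimal homeomorphism. Density follows from Proposition~\ref{p:divide} for $\Z$. Suppose that $0<\hat f<\hat A$. All sufficiently long Birkhoff sums of $f$ lie between $0$ and those of $1_A$. Take a Kakutani--Rokhlin partition with tall columns and with $f$ and $1_A$ constant on levels. In each column select as many levels inside $A$ as the sum of $f$ along the column. Their union $C$ satisfies $\hat C=\hat f$. Now iterate.
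\end{proof}

\section{Construction of an action with a prescribed affine type}
We begin with a reduction. For amenable groups, zero-dimensional extensions of this kind were constructed by Huczek \cite{Huc}.

\begin{prop}\label{p:zero}
Every $\Gamma$-space $Y$ has a free zero-dimensional extension $W\to Y$ inducing an affine homeomorphism $\cM(W)\to\cM(Y)$.
\end{prop}
\begin{proof}
For each $n$ take a finite partition of unity $(\varphi_{n,i})_{i\in I_n}$ on $Y$ with supports of diameter less than $1/n$. Let $Y'$ be the space of all $(y,x,(c_n))\in Y\times\Omega\times\prod_nI_n^\Gamma$ such that $gy\in\supp\varphi_{n,c_n(g)}$ for all $n,g$. It is free, and zero-dimensional because the $c_n$ determine $y$. Every measure in $\cM(Y)$ lifts to $Y'$: draw $x$ from an invariant measure, and the $c_n(g)$ independently with probabilities $\varphi_{n,i}(gy)$.

We claim that for every algebra $\cA$ on $Y'$ and every $\eps>0$ there is a map $\tau\colon Y'\to Y'$ over $Y$ such that $\tau_*\theta$ and $\tau_*\theta'$ are $\eps$-close on $\cA$ whenever $\theta,\theta'\in\cM(Y')$ have the same image in $\cM(Y)$. Given $z\in Y'$, we resample the finitely many coordinates on which $\cA$ depends. Each coordinate uses its own independent uniform labels in $\{1,\dots,k\}$, with $k$ large.
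\begin{itemize}
\item The free coordinate is made constant.
\item The label at $g$ selects $c_n(g)$ according to a probability vector with entries in $\frac1k\Z$. This vector is a locally constant function of $gz$, is uniformly close to $(\varphi_{n,i}(gy))_i$, and vanishes at the indices where the latter does.
\item In a colour coordinate, consider the sites whose label differs from those of their neighbours. In increasing order of label, give each the least colour not yet used by a neighbour. A site is missed with probability at most $2/k$. Complete the colouring by Proposition~\ref{p:greedy}, applied to the product of $Y'$ with the space of labels.
\end{itemize}
Given $z$, the law of the result on $\cA$ is close to a law that depends only on $y$. Replacing the random labels by the map of Proposition~\ref{p:AW} proves the claim.

Let $W$ be the inverse limit of copies of $Y'$ along maps $\tau_n$ given by the claim for $(\cA_n,1/n)$. Here $\cA_n$ contains the pullbacks of the first $n$ clopen subsets of each of the first $n$ copies. Then $\cM(W)\to\cM(Y)$ is injective by the claim, and surjective by compactness.
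\end{proof}

\begin{prop}\label{p:N}
If $\Gamma$ does not have property (T), there are a uniquely ergodic $\Gamma$-space $N$ and continuous functions $\omega_k\colon N\to\{0,1\}$ such that $\int\omega_k\to\frac12$ and $\|\nabla_s\omega_k\|_1\to0$ for all $s\in\Gamma$.
\end{prop}
\begin{proof}
We obtain the measure as the unique ground state of a potential, and then exclude all other measures by means of flows.

\emph{Step 1: the measure.} Let $\Sigma=(\{0,1\}^\N)^\Gamma$, let $\omega_k$ be the $k$-th bit at site $1$, and let finite sets $S_k$ increase to $\Gamma$. By the Glasner--Weiss theorem, there are ergodic measures on $\{0,1\}^\Gamma$ arbitrarily close to the average of the two constant configurations. By the mean ergodic theorem, we can therefore choose an ergodic law $\beta_k$ for the $k$-th bits, and a finitely supported probability $p_k$ on $\Gamma$, such that
$$e_k=\Big|\sum_gp_k(g)\,\omega_k\circ g-\tfrac12\Big|+\sum_{s\in S_k}|\nabla_s\omega_k|$$
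has $\beta_k$-integral less than $1/k$.

Enumerate, with repetitions, the indicators $f_k$ of the clopen subsets of $\Sigma$, so that $f_k$ depends only on the first $k$ bits of each site. Let $F_k$ be a window for $e_k$ and $f_k$. Choose $w_k>0$ with $\sum_kw_k|F_k|(1+\|e_k\|_\infty)<\infty$, and $\gamma_k>0$ with $\sum_{j\ge k}\gamma_j\le w_k/k$. For $t\in[0,1]^\N$ put
$$U=\sum_k(w_ke_k+t_k\gamma_kf_k).$$
The minimum of $\hat U$ on $\cM(\Sigma)$ is concave in each $t_k$. Where it is differentiable in $t_k$, all minimizers give $f_k$ the same integral. By Fubini's theorem we may fix $t$ for which there is a unique minimizer $\nu$.

Compare $\nu$ with the measure obtained by replacing the $k$-th bits by an independent sample of $\beta_k$. This gives $w_k\int e_k\,d\nu\le w_k/k+\sum_{j\ge k}\gamma_j$, so $\int e_k\,d\nu\le2/k$. Thus the $\omega_k$ have the required limits under $\nu$.

\emph{Step 2: a uniform inequality.} Let $f\in C(\Sigma)$ and $c>0$ satisfy $\int(f+c)\,d\nu<0$. We claim that there are a finite $S$ and $M>0$ such that
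\begin{equation}\label{eq:unif}
\int\chi\,(f+c)\le M\sum_{s\in S}\|\nabla_s\chi\|_1
\end{equation}
for every measurable $[0,1]$-valued $\chi$ on any measure-preserving extension of $(\Sigma,\nu)$. Taking conditional expectations and then level sets, it suffices to treat indicators of subsets of $\Sigma$.

Suppose that \eqref{eq:unif} fails for $S_n$, $M=n$ and $1_{B_n}$, for every $n$. Then $\|\nabla_g1_{B_n}\|_1=o(\nu(B_n))$ for all $g$. A subsequence of the conditional measures $\nu(\cdot\mid B_n)$ converges to some $\theta\in\cM(\Sigma)$ with $\int(f+c)\,d\theta\ge0$.

Let $x,x'$ be independent with law $\nu$. Put $x''(g)=x'(g)$ if $gx\in B_n$, and $x''(g)=x(g)$ otherwise; the law of $x''$ is invariant. If $h$ has window $F$, then $h(x'')=1_{B_n}(x)h(x')+(1-1_{B_n}(x))h(x)$ outside a set of measure at most $\sum_{g\in F}\|\nabla_g1_{B_n}\|_1$. This bound is $o(\nu(B_n))$ and is at most $2|F|\nu(B_n)$. Summing over the terms of $U$, dominated convergence and the minimality of $\nu$ give
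$$\int U\,d\nu\le\mathbb E\,U(x'')=\nu(B_n)\int U\,d\nu+\int_{\Sigma\setminus B_n}U\,d\nu+o(\nu(B_n)).$$
Hence $\int U\,d\theta\le\int U\,d\nu$. So $\theta=\nu$, a contradiction.

\emph{Step 3: canonical flows.} Keep $f,c,S,M$. Let $N_f$ be the subset of $\Sigma\times([0,\infty]\times[-2M,2M]^S)^\Gamma$ on which the new coordinates $u,\psi$ at site $1$ satisfy, along the whole orbit,
\begin{gather}
\psi_s=2M\tanh\nabla_su\quad\text{unless }u=u\circ s=\infty,\label{eq:tanh}\\
\dv\psi\ge f,\quad\text{with equality where }u>0.\label{eq:compl}
\end{gather}
These conditions are closed, and every invariant measure on $N_f$ has $\int f\le0$. We show that $\nu$ has exactly one invariant lift to $N_f$.

Suppose that $u\ge0$ and $\psi$, defined on an extension of $(\Sigma,\nu)$, satisfy \eqref{eq:tanh}, and that $\dv\psi\le f$ where $u>0$. For $t\ge0$ let $\chi_t=1_{\{u>t\}}$. Then $\psi_s\nabla_s\chi_t=|\psi_s||\nabla_s\chi_t|$, so \eqref{eq:parts} and \eqref{eq:unif} give
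$$c\int\chi_t\le\sum_s\int|\nabla_s\chi_t|(M-|\psi_s|).$$
We have $|\psi_s|\ge M$ where $|\nabla_su|\ge1$. Integrating in $t$, we get
\begin{equation}\label{eq:L1}
c\int u\le M|S|.
\end{equation}

For existence, let $u$ minimize the strongly convex functional
$$\int\Big(2M\sum_s\log\cosh\nabla_su-fu+\frac\eps2u^2\Big)d\nu$$
over nonnegative $u\in L^2(\nu)$, and define $\psi$ by \eqref{eq:tanh}. Then $\dv\psi-f+\eps u\ge0$, with equality where $u>0$. So \eqref{eq:L1} holds. Moreover, $(f-\dv\psi)^+$ and $\min(u,1)|f-\dv\psi|$ are at most $\eps u$. As $\eps\to0$, any limit of the joint laws of $x$ and $(u(gx),\psi(gx))_g$ is thus an invariant lift supported on $N_f$.

For uniqueness, join two lifts relatively independently over $\nu$, and call their coordinates $u,\psi$ and $u',\psi'$. By \eqref{eq:L1}, $u$ and $u'$ are integrable. By \eqref{eq:parts} and \eqref{eq:compl},
$$\sum_s\int(\psi_s-\psi'_s)(\nabla_su-\nabla_su')=\int(u-u')(\dv\psi-\dv\psi')\le0 .$$
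As $\tanh$ is strictly increasing, $\nabla_su=\nabla_su'$ almost surely for all $s\in S$. So $B=\{u>u'\}$ is $S$-invariant. On $B$ we have $f=\dv\psi$, whence $\int_Bf=0$, and \eqref{eq:unif} forces $B$ to be null. By symmetry $u=u'$, and then $\psi=\psi'$.

Finally, let $N$ be the fibre product over $\Sigma$ of the $N_f$, for $f$ in a countable dense subset of $\{f:\int f\,d\nu<0\}$. The relative product of the lifts belongs to $\cM(N)$. Every element of $\cM(N)$ projects to $\nu$. The last paragraph, applied to each $f$ in a relative joining, shows that any two are equal.
\end{proof}

\begin{prop}\label{p:W}
Let $K$ be a metrizable Choquet simplex, which is Bauer if $\Gamma$ has property (T). There is a free zero-dimensional $\Gamma$-space $W$ with $\cM(W)$ affinely homeomorphic to $K$.
\end{prop}
\begin{proof}
If $K$ is Bauer, apply Proposition~\ref{p:zero} to the trivial action on its extreme boundary. Otherwise take $N$ from Proposition~\ref{p:N}, with its measure $\nu$. By Proposition~\ref{p:zero} we may assume that $N$ is free and zero-dimensional. Call $\chi$ \emph{$(S,\delta)$-invariant} if $\|\nabla_s\chi\|_1<\delta$ for all $s\in S$. We use two facts.
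\begin{enumerate}
\item[(i)] Given $h\in C(N)$ and $\eps>0$, there are $S,\delta$ such that $|\int h\chi-\int h\int\chi|<\eps$ for every $(S,\delta)$-invariant $[0,1]$-valued $\chi$ on any extension of $(N,\nu)$. Indeed, some finite average of translates of $h$ is $\eps/2$-close to $\int h$ in $L^1$.
\item[(ii)] Given $S,\delta$, there is a finitely supported probability $p$ on $\Gamma$ such that $\sum_gp(g)\chi\circ g$ is $(S,\delta)$-invariant for every $[0,1]$-valued $\chi$ on any probability-preserving system. Indeed, if $P$ is the operator of a lazy symmetric random walk with steps in $S^{\pm1}$, then $\|\nabla_sP^n\chi\|_2^2\le C\langle(1-P)P^{2n}\chi,\chi\rangle\le C/n$, where $C$ depends only on $S$.
\end{enumerate}
By (i), functions $\zeta=\sum_{i\le l}2^{-i}\omega_{k_i}$, with $l$ large and $k_1\ll k_2\ll\cdots$, can be made as nearly invariant, and as nearly uniformly distributed on $[0,1]$, as we wish.

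By \cite{LL}, $K$ is the inverse limit of finite-dimensional simplices $\Delta_n$ along affine maps $k_n\colon\Delta_{n+1}\to\Delta_n$. View $\Delta_n$ as the probability vectors on $A_n=\{1,\dots,d_n\}$, and let $Y_n=N\times A_n^\Gamma$. Let $b_n\colon\cM(Y_n)\to\Delta_n$ give the law of the label at site $1$. Let $i_n(a)$ be the product of $\nu$ with the law of a constant labelling whose value has distribution $a$. Then $b_ni_n=\id$, so the inverse limit of the $\cM(Y_n)$ along $g'_n=i_nk_nb_{n+1}$ is $K$.

We claim that $g'_n$ is a uniform limit of maps $\Psi_*$, with $\Psi\colon Y_{n+1}\to Y_n$. Choose first $\zeta$ as above, and then $p$ as in (ii). For $y\in Y_{n+1}$ with labelling $\xi$, put $a(y)=k_n(\sum_gp(g)\delta_{\xi(g)})$. Let $\Psi$ be the identity on $N$, and let the new label at site $1$ be the least $v$ with $\zeta\le a_1+\dots+a_v$.

The following approximations are uniform in $\theta\in\cM(Y_{n+1})$. We have $\int a\,d\theta=k_nb_{n+1}\theta$. Apply (i) to the indicators of the level sets of $\zeta$ and to Lipschitz functions of $a$. It shows that the law of $(\zeta,a)$ is weakly close to the product of Lebesgue measure and the law of $a$. So the new label has law close to $k_nb_{n+1}\theta$, and $\zeta$ is rarely near one of the thresholds $a_1+\dots+a_v$. Since $\zeta$ and $a$ are nearly invariant, so is the new label. By (i) again, it is nearly independent of any clopen partition of $N$ given in advance. This proves the claim.

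We conclude as in Brown's approximation theorem \cite{Brown}. Fix metrics on the $\cM(Y_n)$. Choose $\Psi_n$ inductively so that $g_n=(\Psi_n)_*$ satisfies $d(hg_n,hg'_n)<2^{-n}$ for each of the finitely many compositions $h=h_j\cdots h_{n-1}$ with $h_l\in\{g_l,g'_l\}$, including the empty one. Then $(\theta_n)\mapsto(\lim_ng_j\cdots g_{n-1}\theta_n)_j$ is a continuous affine map from the inverse limit along $(g'_n)$ to the inverse limit along $(g_n)$. Exchanging $g$ and $g'$ gives its inverse. So $W=\varprojlim(Y_n,\Psi_n)$ is as required.
\end{proof}

\section{Constraints do not prevent local modifications}
A nonamenable group carries a bounded flow of uniformly positive divergence \cite{BW}. We need such a flow to live on a space with an integral charge.

\begin{prop}\label{p:ponzi}
If $\Gamma$ is not amenable, there are a finite $S_0\subseteq\Gamma$, a constant $\kappa>0$, a zero-dimensional $\Gamma$-space $P$ with a $\Z$-charge $\theta_P$ of mass $1$, and a continuous flow $q\colon P\to[-1,1]^{S_0}$ with $\dv q\ge\kappa$.
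\end{prop}
\begin{proof}
Apply \eqref{eq:HB} to $f=1$ on $\beta\Gamma$ and rescale. For suitable $S_0$ and $\kappa$, the set $\Pi$ of all $x\in([-1,1]^{S_0})^\Gamma$ with $\sum_s(x_s(g)-x_s(s^{-1}g))\ge\kappa$ for all $g$ is nonempty. It is compact, convex and invariant.

Call \emph{box} a subset of $\Pi$ defined by finitely many conditions $x_s(g)\le t$ or $x_s(g)\ge t$, with $t\in\Q$. Let $P$ be the Stone space of the Boolean algebra generated by the boxes. Each point of $P$ determines a point of $\Pi$, continuously and equivariantly, and this defines $q$.

The indicators of nonempty boxes span $C(P,\Z)$. Put $\theta_P(\sum a_i1_{C_i})=\sum a_i$. To see that this is well defined, project a relation $\sum a_i1_{C_i}=0$ to the finitely many coordinates involved. We get a relation between indicators of nonempty compact convex subsets of some $\R^n$. Then $\sum a_i=0$, by the existence of the Euler characteristic \cite[Chapter 5]{KR}.
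\end{proof}

If $\Gamma$ is amenable, we let $P$ be a point with its charge of mass $1$. Fix a continuous surjection $\cC\to[-1,1]$. A continuous $[-1,1]$-valued function on a zero-dimensional compact space is uniformly approximated by images of locally constant $\cC$-valued functions. We call these \emph{encodings} of it.

\begin{defn}
A \emph{system} is given by an integer $n\ge0$, finite sets $S_1,\dots,S_n\supseteq S_0$, and locally constant functions $f_k$ on $\Omega\times\prod_{i<k}(\cC^{S_i})^\Gamma$ with $\max f_k<\kappa$. If $\Gamma$ is amenable we only allow $n=0$. On $\Omega\times\prod_{k\le n}(\cC^{S_k})^\Gamma$, let $\psi^k$ be the $[-1,1]$-valued flow read from the $k$-th factor at site $1$. For $r\geq0$ put
$$Z^r=\{x:f_k(gx)+r\le\dv\psi^k(gx)\text{ for all }k\le n,\ g\in\Gamma\}.$$
We identify the system with the free $\Gamma$-space $Z=Z^0$, and put $Z^+=\bigcup_{r>0}Z^r$.
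\end{defn}

We always take $r$ so small that $\max f_k+r<\kappa$ for all $k$. A map into $Z^+$, or a charge on $Z^+$, means one into, or on, some $Z^r$ with $r>0$. We extend $q$ by zero to $S_k$. Encoding $q$ in all the flow coordinates gives a map $\Omega\times P\to Z^+$. If $Z$ is a system, so are $Z\times\Omega$ and $Z\times A^\Gamma$ for finite $A$.

If $x,x'\in Z^+$ differ at finitely many sites, then
$$\lambda_{x,x'}(f)=\sum_{g\in\Gamma}\big(f(gx')-f(gx)\big)$$
is a finite sum and defines a $\Z$-charge of mass $0$ on $Z^+$. If they differ at most at site $1$, we call $(x,x')$ a \emph{move}. For an algebra $\cA$ on $Z$, let $\Lambda_\cA$ be the group generated by the restrictions to $\cA$ of the charges of moves. It consists of integer vectors, so it is finitely generated. Let $V_\cA$ be the space of restrictions to $\cA$ of the real charges of mass $0$ on $Z^+$.

We will use the following formula. Let $\rho,\rho'\colon Y\to Z^+$ be maps, with $Y$ zero-dimensional, let $B\subseteq Y$ be clopen, and let $E\subseteq\Gamma$ be finite. Suppose that $\rho(y)$ and $\rho'(y)$ differ only on the sets $Eh$ with $hy\in B$. Suppose also that $B$ is $F^{-1}E$-separated, where $F$ is a window of $\cA$. For $y\in B$, let $\rho''(y)$ agree with $\rho'(y)$ on $E$ and with $\rho(y)$ elsewhere, and assume that it lies in $Z^+$. Then, for every charge $\theta$ on $Y$,
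\begin{equation}\label{eq:local}
\rho'_*\theta-\rho_*\theta=\theta\big(y\mapsto1_B(y)\,\lambda_{\rho(y),\rho''(y)}\big)\quad\text{on }\cA.
\end{equation}
Indeed, at most one of the sets $Eh$ meets $F$. So for $\cA$-measurable $f$,
$$f\circ\rho'-f\circ\rho=\sum_{h\in E^{-1}F}(1_Bd_h)\circ h,\qquad d_h(y)=f(h^{-1}\rho''(y))-f(h^{-1}\rho(y)),$$
and $\sum_hd_h(y)=\lambda_{\rho(y),\rho''(y)}(f)$.

\begin{prop}\label{p:homotopy}
Let $\rho,\rho'\colon Y\to Z^+$ be maps, with $Y$ zero-dimensional, and let $\theta$ be a $G$-charge on $Y$. On any algebra $\cA$, the difference $\rho'_*\theta-\rho_*\theta$ is a combination of elements of $\Lambda_\cA$ with coefficients in $G$. Moreover, $\Lambda_\cA$ spans $V_\cA$.
\end{prop}
\begin{proof}
The space $Y$ is free, since it maps to $\Omega$. Call $\rho,\rho'$ \emph{close} if there is $r>0$ such that, for all $y$, every configuration that agrees at each site with $\rho(y)$ or with $\rho'(y)$ lies in $Z^r$. For close maps, take a sufficiently separated clopen partition $(B_i)$ of $Y$. Let $\rho_i(y)$ follow $\rho'(y)$ at the sites $g$ with $gy\in B_1\cup\dots\cup B_i$, and $\rho(y)$ elsewhere. Formula \eqref{eq:local} with $E=\{1\}$, applied to each pair $\rho_{i-1},\rho_i$, gives the result.

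In general, replace $Y,\theta$ by $Y\times P,\theta\otimes\theta_P$. It suffices to join $\rho$ to $\rho'$ by a chain of close maps. For $k=n,\dots,1$ in turn, pass through accurate encodings of $(1-t)\psi^k\circ\rho+tq$ in the $k$-th flow coordinate, increasing $t$ from $0$ to $1$ in small steps. Consecutive maps are close. Indeed, the $k$-th constraint is convex in $\psi^k$ and holds with a margin at both ends. The earlier constraints do not involve $\psi^k$. The later ones hold whatever the other coordinates are, because their flows already encode $q$.

Do the same for $\rho'$, ending with the same encodings of $q$. Now only the $\Omega$-components differ, and they are unconstrained. For each $j\in J$, Proposition~\ref{p:greedy} provides a third colouring which avoids, at each site, the colours given to its neighbours by $\rho$ and by $\rho'$. This yields a map close to both.

Finally, $Z^+$ has a real charge $\theta_1$ of mass $1$, pushed forward from $\Omega\times P$. If $\theta$ is a real charge of mass $0$ on $Z^+$, the two projections of $\theta\otimes\theta_1$ are $\theta$ and $0$. So $\theta|_\cA$ is in the span of $\Lambda_\cA$.
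\end{proof}

\begin{prop}\label{p:glue}
Let $r>0$, $y\in Z^r$, and let $E\subseteq\Gamma$ be finite. Let $J_0\subseteq J$ be a finite set containing the colour coordinates on which the $f_k$ depend. There are a finite $E'\supseteq E$ and a continuous function $T\colon Z^r\to Z^{r/2}$ such that:
\begin{enumerate}
\item $Tx$ agrees with $x$ outside $E'$, and everywhere in the colour coordinates outside $J_0$;
\item $Tx$ agrees with $y$ on $E$ in all the other coordinates.
\end{enumerate}
\end{prop}
\begin{proof}
We use induction on $n$. If $n=0$, copy $y$ on $E$. Then, for each $j\in J_0$, recolour one at a time the neighbours of $E$ outside $E$, avoiding the current colours of their own neighbours.

Let $n>0$ and $6|S_n|\eta<r/2$. Call a finitely supported $\chi\colon\Gamma\to[0,1]$ a \emph{cutoff} if $|\chi(sg)-\chi(g)|\le\eta$ for all $s\in S_n$ and all $g$. Using the distance in the graph with edges $\{g,sg\}$, one finds a cutoff equal to $1$ on any given finite set. Let $F$ be a window of $f_n$, and take a cutoff $\chi$ equal to $1$ on $E$. Apply the induction hypothesis to $E_1=F\supp\chi$. This gives a set $E_1'$ and defines all coordinates of $Tx$ except the last flow.

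Take a cutoff $\chi'$ equal to $1$ on $F^{-1}E_1'$, and fix $p\in P$. At site $g$ we want the last flow to be
$$\chi(g)\,\psi^n(gy)+(\chi'(g)-\chi(g))\,q(gp)+(1-\chi'(g))\,\psi^n(gx).$$
Copy the entries of $y$ on $E$, keep those of $x$ outside $E'=\supp\chi'$, and encode this value within $\eta$ at the remaining sites. Up to an error of $6|S_n|\eta$, the divergence at $g$ is the same convex combination of the three divergences.

If $\chi(g)>0$, then $f_n(gTx)=f_n(gy)$. If $\chi'(g)<1$, then $f_n(gTx)=f_n(gx)$. Also $\dv q\ge\kappa>\max f_n+r$. So each divergence with a positive coefficient is at least $f_n(gTx)+r$.
\end{proof}

\begin{prop}\label{p:plant}
Let $\cA$ be an algebra on a system $Z$, and $r>0$. There are generators $\lambda_1,\dots,\lambda_d$ of $\Lambda_\cA$ and a locally constant function $D$ on $Z^r$, whose values are integer vectors in $V_\cA$, with the following property. Put $I=\{0,1\}^d$. For every $\eta>0$ there are a clopen $B\subseteq\Omega$ meeting every orbit, with $\hat B<\eta$, and a map $\Phi\colon Z^r\times\Omega\times I^\Gamma\to Z^+$ such that:
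\begin{enumerate}
\item if $A\in\cA$ meets $Z^+$, then $\Phi^{-1}A$ meets every orbit;
\item for every charge $\theta$, with marginal $\theta_Z$ on $Z^r$, we have on $\cA$
$$\Phi_*\theta=\theta_Z+\theta(1_BD)+\sum_j\theta(1_B\,\xi_j)\,\lambda_j,$$
where $\xi_j$ denotes the $j$-th bit at site $1$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose moves $(y_j,y_j')$, $j\le d$, whose charges $\lambda_j$ generate $\Lambda_\cA$. For each atom meeting $Z^+$, include a trivial move $y_j=y_j'$ in that atom. Decrease $r$ so that all these points lie in $Z^r$. Let $J_0$ be a finite set containing the colour coordinates used by $\cA$ and by the $f_k$. Let $F$ be a finite symmetric set containing windows for $\cA$ and the $f_k$, the sets $S_k$, and the $s_i$ with $i\in J_0$.

Apply Proposition~\ref{p:glue} to $y_j$ and $E=F^2$, obtaining $T_j^0$. Let $T_j^1x$ be $T_j^0x$ with the entries copied from $y_j$ at site $1$ replaced by those of $y_j'$. Any condition affected by this change only involves sites in $F^2$. So $T_j^1x\in Z^{r/2}$, and $\lambda_{T_j^0x,T_j^1x}=\lambda_j$ on $\cA$.

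To \emph{apply $T$ at $h$} to $x$ means to make the changes that turn $x$ into $h^{-1}T(hx)$. Fix sites $g_1,\dots,g_d$ so far apart that no set $Fg$ meets two of the regions changed by applying the $T_j^0$ or $T_j^1$ at $g_j$. For $\epsilon\in I$, let $T^\epsilon$ apply each $T_j^{\epsilon_j}$ at $g_j$. Then $T^\epsilon x\in Z^{r/2}$, and on $\cA$
$$\lambda_{x,T^\epsilon x}=D(x)+\sum_j\epsilon_j\lambda_j,\qquad D(x):=\lambda_{x,T^0x}|_\cA .$$

Take a sufficiently separated clopen $B\subseteq\Omega$ meeting every orbit. Let $\Phi(x,z,\xi)$ be obtained from $x$ by applying $T^{\xi(h)}$ at every $h$ with $hz\in B$. Each constraint sees at most one changed region, so $\Phi$ maps into $Z^{r/2}$. The trivial moves give (1), and \eqref{eq:local} gives (2).
\end{proof}

The next proposition removes unwanted invariant measures.

\begin{prop}\label{p:exclude}
Let $Y$ be a zero-dimensional $\Gamma$-space with $\cM(Y)\neq\emptyset$, and $\sigma\colon Y\to Z^{2r}$ a map, where $r>0$. Suppose that, on an algebra $\cA$, every element of $\sigma_*\cM(Y)$ is at distance less than $\eps$ from a compact convex set $Q$. Then there are a system $Z_1$ and maps $\pi\colon Z_1\to Z^r$ and $\sigma_1\colon Y\to Z_1^+$ such that $\pi\sigma_1=\sigma$ and $\pi_*\cM(Z_1)$ is within $2\eps$ of $Q$ on $\cA$.
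\end{prop}
\begin{proof}
Suppose that $\Gamma$ is not amenable. By separation and compactness, there are finitely many $\cA$-measurable functions $h_i$, with negative integrals on $\sigma_*\cM(Y)$, such that any probability measure giving all of them nonpositive integrals is within $2\eps$ of $Q$. Extend them to locally constant functions on the ambient product.

By \eqref{eq:HB} we have $h_i\circ\sigma<\dv\phi^i$ for continuous flows $\phi^i$ on $Y$. After rescaling, $\max h_i<\kappa$ and $|\phi^i|\le1$. Let $Z_1$ be defined by the functions $f_k+r$ followed by the $h_i$. Let $\pi$ be the projection, and let $\sigma_1$ consist of $\sigma$ and encodings of the $\phi^i$. Every invariant measure on $Z_1$ has $\int h_i\le0$, as required.

Suppose now that $\Gamma$ is amenable, so that $Z=\Omega$. Let $J_0$ be the colour coordinates used by $\cA$, and let $F$ be a finite symmetric window of $\cA$ containing the $s_j$, $j\in J_0$. Put $e_E(x)=|E|^{-1}\sum_{g\in E}\delta_{gx}$, restricted to $\cA$. By compactness, if $E$ is a sufficiently invariant finite set, then $e_E(\sigma y)$ is at distance less than $\eps$ from $Q$ for all $y\in Y$.

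By \cite[Corollary 3.5]{DH}, for any $\delta>0$ there are finitely many clopen sets $O_i\subseteq\Omega$ and finite sets $E_i$, as invariant as we wish, such that the sets $gO_i$ ($g\in E_i$) are pairwise disjoint and their union has measure above $1-\delta$ for all invariant measures. Let $Z_1=\Omega\times\Omega$. The \emph{tiles} of $(x,z)$ are the sets $E_ih$ with $hz\in O_i$. Such a tile is \emph{bad} if $e_{E_i}(hx)$ is at distance at least $\eps$ from $Q$.

Fix $y_0\in Y$. On each bad tile, replace the free coordinate and the $J_0$-colours of $x$ by those of $h^{-1}\sigma(y_0)$. For each $j\in J_0$, erase the colours of the sites of bad tiles that have a neighbour outside their tile, and restore them by Proposition~\ref{p:greedy}. Call the result $\pi(x,z)$.

If $F^2g\subseteq E_i$, then $gh\pi(x,z)$ lies in the same atom as $g\sigma(y_0)$ when the tile is bad, and as $ghx$ otherwise. So for small $\delta$ and sufficiently invariant $E_i$, every element of $\pi_*\cM(Z_1)$ is within $\eps$ of an average of vectors that are within $\eps$ of $Q$. Finally, $\sigma_1=(\sigma,\sigma)$ produces no bad tiles, so $\pi\sigma_1=\sigma$.
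\end{proof}

We can now identify $R(\Gamma)$.

\begin{prop}\label{p:R}
There is an $R(\Gamma)$-charge of mass $1$ on $\Omega$. If $G$ is a subgroup of $\R$ and some free zero-dimensional $\Gamma$-space has a $G$-charge of mass $1$, then $R(\Gamma)\subseteq G$. In particular $R(\Gamma)\subseteq\Q$.
\end{prop}
\begin{proof}
Let $\mathcal N\subseteq C(\Omega,\Z)$ be the common kernel of the charges of moves. It contains $1$ and every $f-f\circ g$. By Proposition~\ref{p:homotopy}, all real charges of mass $1$ agree on $\mathcal N$. Their common values lie in $R(\Gamma)$, since every free Cantor action maps to $\Omega$.

The quotient $C(\Omega,\Z)/\mathcal N$ embeds as a countable subgroup of $\Z^\N$, so it is free \cite{Specker}. Hence there is a group retraction $p$ onto $\mathcal N$. For $\nu\in\cM(\Omega)$, the formula $f\mapsto\int p(f)\,d\nu$ defines the required charge.

Now let $c\in R(\Gamma)$, and take $f\in C(\Omega,\Z)$ with $\hat f\equiv c$. Apply Proposition~\ref{p:plant} to an algebra for which $f$ is measurable, and to the products of $\nu\otimes\nu$ with the constant configurations of bits. It gives $\nu(B)\lambda_j(f)=0$ for all $j$, so $f\in\mathcal N$. A $G$-charge of mass $1$ on a free space pushes forward to $\Omega$, where it takes the value $c$ on $f$. So $c\in G$. Example~\ref{e:coind} gives the last assertion.
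\end{proof}

\section{Construction of a free minimal action}
By Propositions~\ref{p:scale} and~\ref{p:R}, condition (a) of Theorem~\ref{t:main} is equivalent to $R(\Gamma)\subseteq H(K)$. It is therefore necessary, by the definition of $R(\Gamma)$. Condition (b) is necessary by the Glasner--Weiss theorem.

We now fix a dynamical simplex $K$ satisfying (a) and (b), and write $H=H(K)$. We take $W$ from Proposition~\ref{p:W} and identify $\cM(W)$ with $K$. Evaluating an $H$-charge at $\mu\in K$ gives a real charge. For $m\colon\cA\to H$, we write $m_\mu$ for its evaluation at $\mu$, and put $m(K)=\{m_\mu:\mu\in K\}$.

\begin{defn}
Let $Z$ be a system, $\cA$ an algebra on $Z$, and $m\colon\cA\to H$. The triple $(Z,\cA,m)$ is \emph{admissible} if the following hold for some $r>0$, hence for all smaller $r>0$.
\begin{enumerate}
\item[(A)] $m$ is the restriction of an $H$-charge of mass $1$ on $Z^r$, and $m(A)>0$ for all nonempty $A\in\cA$.
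\item[(B)] For every locally constant $D\colon Z^r\to V_\cA$ there is $\eta>0$ with the following property. For every clopen $B\subseteq W$ with $\hat B<\eta$, and every $\delta>0$, there is a map $\sigma\colon W\to Z^r$ such that, on $\cA$,
$$\Big\|\sigma_*\mu+\int_BD\circ\sigma\,d\mu-m_\mu\Big\|<\delta\quad\text{for all }\mu\in K.$$
\end{enumerate}
\end{defn}

Condition (B) says that $m$ can be approximated from $W$, even after allowing for the bias caused by planting patterns along a small set. By Proposition~\ref{p:R} and (a), the trivial algebra on $\Omega$, with $m(\Omega)=1$, gives an admissible triple. We have two ways of extending admissible triples.

\begin{prop}\label{p:split}
Let $(Z,\cA,m)$ be admissible, $A$ an atom of $\cA$, and $h\in H$ with $0<h<m(A)$. Let $Z'=Z\times\{0,1\}^\Gamma$, and let $\cA'$ be generated by $\cA$ and $A'=A\times\{\xi:\xi(1)=1\}$. Extend $m$ additively by $m'(A')=h$. Then $(Z',\cA',m')$ is admissible.
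\end{prop}
\begin{proof}
Let $L$ be a charge extending $m$, and pick $x\in A\cap Z^r$. Let $\lambda$ be the charge of the move that flips the bit at site $1$ in $(x,0)$. Then $L\otimes\delta_0+h\lambda$ extends $m'$, which proves (A).

Let $D'$ be given as in (B), and suppose that it depends on the bits in a window $F$. Apply (B) to $D(x)=D'(x,0)|_\cA$, with $\eta$ and $\delta$ small, obtaining $\sigma$. The function
$$a(\mu)=h(\mu)-\int_BD'(\sigma w,0)(A')\,d\mu(w)$$
lies between $0$ and $\mu(\sigma^{-1}A\setminus FB)$, because these two functions are uniformly close to $h$ and to $m(A)$ respectively. Proposition~\ref{p:divide} gives a clopen $C\subseteq\sigma^{-1}A\setminus FB$ with $\hat C$ as close to $a$ as we wish. Put $\sigma'(w)=(\sigma w,(1_C(gw))_g)$. On $B$ we have $D'(\sigma'w)=D'(\sigma w,0)$, so $\sigma'$ is as required.
\end{proof}

\begin{prop}\label{p:step}
Let $(Z,\cA,m)$ be admissible, $\cB\supseteq\cA$ an algebra, and $\eps>0$. There are an admissible triple $(Z',\cA',m')$ and a map $\pi\colon Z'\to Z$ such that:
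\begin{enumerate}
\item $\cA'=\pi^{-1}\cB$, and $m'(\pi^{-1}A)=m(A)$ for all $A\in\cA$;
\item every nonempty element of $\cA'$ meets every orbit;
\item $\pi_*\cM(Z')$ is within $\eps$ of $m(K)$ on $\cA$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $2r$ witness admissibility, and let $L$ be a charge extending $m$. Apply Proposition~\ref{p:plant} to $\cB$ and $r$. We get $D$ and $\lambda_1,\dots,\lambda_d$; put $c=\max\|D\|+\sum\|\lambda_j\|$. Take $\eta$ as in (B) for the function $(D+\frac12\sum\lambda_j)|_\cA$, with $c\eta<\eps/8$. Let $B_0\subseteq\Omega$ and $\Phi$ be given by Proposition~\ref{p:plant} for this $\eta$.

Fix a map $\alpha\colon W\to\Omega$, and let $B=\alpha^{-1}B_0$. This set meets every orbit, so $\min\hat B>0$. For a small $\delta<\eps/8$, let $\sigma\colon W\to Z^{2r}$ be given by (B). On $\cB$, put
$$t_\mu=\sigma_*\mu+\int_BD\circ\sigma\,d\mu .$$

\emph{The new values.} On $\cA$, the vector $t+\frac12\hat B\sum\lambda_j$ is within $\delta$ of $m$. The difference lies in $V_\cA$, which is spanned by the restrictions of the $\lambda_j$. So, if $\delta$ is small enough, there are $a_j\in\Aff(K)$ with
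\begin{equation}\label{eq:aj}
0<a_j<\hat B
\end{equation}
such that $t+\sum a_j\lambda_j$ equals $m$ on $\cA$.

The function $t+\sum a_j\lambda_j-L$ then takes its values in the kernel of the restriction $V_\cB\to V_\cA$. This kernel has a basis in $\Lambda_\cB$, since $\Lambda_\cB$ spans $V_\cB$ and restriction preserves integer vectors. Approximate the coordinates in that basis by elements of $H$, and adjust the $a_j$ accordingly, keeping \eqref{eq:aj}. We obtain an $H$-charge $L_1$ of mass $1$ on $Z^+$ which extends $m$ and satisfies
\begin{equation}\label{eq:L}
L_1=t+\sum_ja_j\lambda_j\quad\text{on }\cB .
\end{equation}

\emph{The new system.} On $\cA$, the set $\sigma_*\cM(W)$ is within $\delta+c\eta<\eps/4$ of $m(K)$. Proposition~\ref{p:exclude} gives $Z_1$, $\pi_1$ and $\sigma_1$, with $\pi_{1*}\cM(Z_1)$ within $\eps/2$ of $m(K)$. Put
$$Z'=Z_1\times\Omega\times I^\Gamma,\qquad\pi=\Phi\circ(\pi_1\times\id),\qquad\cA'=\pi^{-1}\cB .$$
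Items (2) and (3) follow from Proposition~\ref{p:plant}. The atoms of $\cB$ with empty preimage are exactly those that miss $Z^+$, and $L_1$ vanishes on them. So $m'(\pi^{-1}A)=L_1(A)$ is well defined, and (1) holds. We identify vectors on $\cA'$ with vectors on $\cB$ vanishing on those atoms. Then $V_{\cA'}\subseteq V_\cB$.

Define $\rho\colon W\times I^\Gamma\to Z'^+$ by $\rho(w,\xi)=(\sigma_1w,\alpha w,\xi)$. For every charge $\theta$ on $W\times I^\Gamma$, with marginal $\theta_W$, we have on $\cB$
\begin{equation}\label{eq:linear}
\pi_*\rho_*\theta=\sigma_*\theta_W+\theta(1_B\,D\circ\sigma)+\sum_j\theta(1_B\,\xi_j)\,\lambda_j .
\end{equation}

\emph{Proof of} (A). Fix $\mu\in K$. Let $\theta$ be the product of $\mu$ with independent bits, where $\xi_j=1$ with probability $a_j(\mu)/\mu(B)$. By \eqref{eq:L} and \eqref{eq:linear}, $m'_\mu$ is the restriction of the invariant probability measure $\rho_*\theta$. By (2), it is positive on nonempty sets.

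Next, suppose that $L_1$ lives on $Z^{r_1}$. There is a map $\gamma\colon Z^{r_1}\times P\to Z'^+$, which factors through $\Omega\times P$. Put $L'=\gamma_*(L_1\otimes\theta_P)$. Apply Proposition~\ref{p:homotopy} to $\pi\gamma$ and the projection onto $Z^{r_1}$. It gives $L_1-\pi_*L'=\sum h_j\lambda_j$ on $\cB$, with $h_j\in H$.

Fix $w\in B$, and let $\epsilon^j\in I^\Gamma$ have a single nonzero bit, the $j$-th one at site $1$. The formula
$$\theta_j(f)=\sum_g\big(f(gw,g\epsilon^j)-f(gw,0)\big)$$
defines a $\Z$-charge on $W\times I^\Gamma$ with zero marginal on $W$. By \eqref{eq:linear}, $\pi_*\rho_*\theta_j=\lambda_j$ on $\cB$. Hence $L'+\sum h_j\rho_*\theta_j$ is an $H$-charge of mass $1$ on $Z'^+$ extending $m'$.

\emph{Proof of} (B). Take $r'>0$ such that $Z'^{r'}$ carries this charge and contains the image of $\rho$. Let $D'\colon Z'^{r'}\to V_{\cA'}$ be locally constant, and suppose that $D'\circ\rho$ depends on the bits in a window $F$. If $B'\subseteq W$ is clopen and $\hat B'<\eta'$, we can write
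$$\int_{B'}D'(\rho(w,0))\,d\mu(w)=\sum_jb_j(\mu)\lambda_j,$$
with $b_j\in\Aff(K)$ of norm $O(\eta')$. By \eqref{eq:aj}, for small $\eta'$ we have $0\le a_j-b_j\le\widehat{B\setminus FB'}$.

Proposition~\ref{p:divide} gives clopen sets $C_j\subseteq B\setminus FB'$ with $\hat C_j$ as close to $a_j-b_j$ as we wish. Let $\xi(w)\in I^\Gamma$ have $j$-th bit $1_{C_j}(gw)$ at site $g$, and put $\sigma'(w)=\rho(w,\xi(w))$. On $B'$ we have $D'(\sigma'w)=D'(\rho(w,0))$. So \eqref{eq:linear} yields
$$\sigma'_*\mu+\int_{B'}D'\circ\sigma'\,d\mu=t_\mu+\sum_j\big(\mu(C_j)+b_j(\mu)\big)\lambda_j .$$
By \eqref{eq:L}, this is uniformly as close to $m'_\mu$ as we wish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Only sufficiency remains. Enumerate the clopen subsets $C_1,C_2,\dots$ of $X$. We build admissible triples $(Z_n,\cA_n,m_n)$, maps $\pi_n\colon Z_{n+1}\to Z_n$, and Boolean embeddings $\iota_n$ of $\cA_n$ into the clopen algebra of $X$, such that
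$$\widehat{\iota_nA}=m_n(A),\qquad\pi_n^{-1}A\in\cA_{n+1},\qquad\iota_{n+1}(\pi_n^{-1}A)=\iota_nA\qquad(A\in\cA_n).$$

Start from the trivial algebra on $\Omega$. At stage $n$, consider each atom $A$ such that $C_n$ cuts $\iota_nA$ into two nonempty pieces. Apply Proposition~\ref{p:split} with $h=\widehat{C_n\cap\iota_nA}$, and send $A'$ to $C_n\cap\iota_nA$. After these finitely many steps, $C_n$ is in the range of the embedding.

Then apply Proposition~\ref{p:step} with $\eps=1/n$, choosing $\cB$ to contain the pullbacks of the first $n$ clopen subsets of each of $Z_1,\dots,Z_n$. Extend the embedding to the new algebra by Proposition~\ref{p:scale}. This completes stage $n$.

Let $Y=\varprojlim(Z_n,\pi_n)$. A nonempty element of $\cA_n$ has nonempty pullbacks at all later stages, hence in $Y$. Every clopen subset of $Y$ is the pullback of an element of some $\cA_n$. So the $\iota_n$ define an isomorphism between the clopen algebras of $Y$ and $X$, which we use to identify these spaces.

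The resulting action is free because it maps to $\Omega$. It is minimal by item (2) of Proposition~\ref{p:step}. Given a clopen set and $g\in\Gamma$, there is $n$ such that this set and its translate come from elements $A$ and $gA$ of $\cA_n$. Since $m_n$ is the restriction of a charge, $m_n(A)=m_n(gA)$. So every element of $K$ is invariant. Conversely, by item (3), any invariant probability measure is within $1/n$ of an element of $K$ on $\iota_n\cA_n$, for every $n$. As $K$ is compact, the measure belongs to $K$.
\end{proof}

\section{Torsion forces divisibility}
We finish by making condition (a) more explicit.

\begin{prop}\label{p:tors}
\begin{enumerate}
\item If $F$ is a finite subgroup of $\Gamma$, then $1/|F|\in R(\Gamma)$.
\item We have $R(\Gamma)\subseteq\Z[1/p:p\text{ is the prime order of an element of }\Gamma]$.
\item If $\Gamma'$ has finite index $n$ in $\Gamma$, then $R(\Gamma)\subseteq\frac1nR(\Gamma')$.
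\end{enumerate}
\end{prop}
\begin{proof}
Proposition~\ref{p:greedy}(1) gives a clopen fundamental domain for $F$, which proves (1). Item (2) follows from Example~\ref{e:coind} and Proposition~\ref{p:R}. For (3), take a free $\Gamma'$-space with an $R(\Gamma')$-charge $L$ of mass $1$. The induced $\Gamma$-space is free and consists of $n$ copies of it. Put $L/n$ on each copy and apply Proposition~\ref{p:R}.
\end{proof}

For instance, $R(\Z^d\times F)=\frac1{|F|}\Z$ when $F$ is finite and $d\geq1$. One might expect $R(\Gamma)$ always to be generated by the numbers in (1). It is not. The example below was suggested by a similar phenomenon for the exponents of Farrell cohomology \cite{AC}.

\begin{example}\label{e:heis}
Let $\Gamma=\langle a,b,c\mid ab=cba,\ c\text{ central},\ c^n=1\rangle$, with $n\ge2$. Every finite subgroup lies in $\langle c\rangle$, which has order $n$. We show that $R(\Gamma)=\frac1{n^2}\Z$.

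The subgroup $\langle a^n,b\rangle\cong\Z^2$ has index $n^2$, which gives one inclusion. For the other, let $Y$ be a free Cantor $\Gamma$-space. A clopen fundamental domain for $\langle c\rangle$ gives a continuous $u\colon Y\to\Z/n$ with $u\circ c=u+1$. The functions $u\circ a-u$ and $u\circ b-u$ are $c$-invariant. Let $p$ and $q$ be their respective lifts to $\{0,\dots,n-1\}$. Modulo $n$,
$$(p\circ b-p)-(q\circ a-q)\equiv u\circ ab-u\circ ba\equiv1 .$$
So $f=\frac1n\big(1-(p\circ b-p)+(q\circ a-q)\big)$ is integer-valued and $c$-invariant, and it has integral $1/n$ for every invariant measure. Then $f\,1_{\{u=0\}}$ has integral $1/n^2$.
\end{example}

Two questions are left open. First, for nonamenable $\Gamma$, Theorem~\ref{t:main} decides which dynamical simplices occur, but does not say whether other sets can occur. In view of the minimal actions without dynamical comparison constructed in \cite{BP}, it would be interesting to know whether, and which, sets that are not good arise from free minimal actions. Second, our construction controls measures but not orbits. For a general amenable $\Gamma$, we do not know whether the action in Theorem~\ref{t:main} can be chosen orbit equivalent to a minimal homeomorphism.

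\begin{thebibliography}{GMPS}
\bibitem[AW]{AW} M. Ab\'ert and B. Weiss, \emph{Bernoulli actions are weakly contained in any free action}, Ergodic Theory Dynam. Systems 33 (2013).
\bibitem[AC]{AC} A. Adem and J. F. Carlson, \emph{Discrete groups with large exponents in cohomology}, J. Pure Appl. Algebra 66 (1990).
\bibitem[Ak]{Akin} E. Akin, \emph{Good measures on Cantor space}, Trans. Amer. Math. Soc. 357 (2005).
\bibitem[Be]{Ber} A. Bernshteyn, \emph{Probabilistic constructions in continuous combinatorics and a bridge to distributed algorithms}, arXiv:2102.08797.
\bibitem[BW]{BW} J. Block and S. Weinberger, \emph{Aperiodic tilings, positive scalar curvature, and amenability of spaces}, J. Amer. Math. Soc. 5 (1992).
\bibitem[BP]{BP} P. Boldrini and A. Prasad, \emph{Topologically free minimal actions without dynamical comparison}, arXiv:2607.01896.
\bibitem[Br]{Brown} M. Brown, \emph{Some applications of an approximation theorem for inverse limits}, Proc. Amer. Math. Soc. 11 (1960).
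\bibitem[CC]{CC} P. Cecchi and M. I. Cortez, \emph{Invariant measures for actions of congruent monotileable amenable groups}, Groups Geom. Dyn. 13 (2019).
\bibitem[CP]{CP} M. I. Cortez and S. Petite, \emph{Invariant measures and orbit equivalence for generalized Toeplitz subshifts}, Groups Geom. Dyn. 8 (2014).
\bibitem[Da]{Dahl} H. Dahl, \emph{Cantor minimal systems and AF equivalence relations}, PhD thesis, 2008.
\bibitem[Do]{Dow} T. Downarowicz, \emph{The Choquet simplex of invariant measures for minimal flows}, Israel J. Math. 74 (1991).
\bibitem[DH]{DH} T. Downarowicz and D. Huczek, \emph{Dynamical quasitilings of amenable groups}, arXiv:1705.07365.
\bibitem[El]{Elek} G. Elek, \emph{Free minimal actions of countable groups with invariant probability measures}, arXiv:1805.11149.
\bibitem[GMPS]{GMPS} T. Giordano, H. Matui, I. F. Putnam and C. F. Skau, \emph{Orbit equivalence for Cantor minimal $\Z^d$-systems}, Invent. Math. 179 (2010).
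\bibitem[GPS]{GPS} T. Giordano, I. F. Putnam and C. F. Skau, \emph{Topological orbit equivalence and $C^*$-crossed products}, J. Reine Angew. Math. 469 (1995).
\bibitem[Gl]{Glasner} E. Glasner, \emph{Affine evaluation maps, dimension groups, and fair measures}, arXiv:2608.18700.
\bibitem[GL]{GL} E. Glasner and C. Liu, \emph{Comparison and almost finiteness for actions of amenable groups}, arXiv:2609.23702.
\bibitem[GW1]{GW95} E. Glasner and B. Weiss, \emph{Weak orbit equivalence of Cantor minimal systems}, Internat. J. Math. 6 (1995).
\bibitem[GW2]{GW97} E. Glasner and B. Weiss, \emph{Kazhdan's property T and the geometry of the collection of invariant measures}, Geom. Funct. Anal. 7 (1997).
\bibitem[Hu]{Huc} D. Huczek, \emph{Zero-dimensional extensions of amenable group actions}, arXiv:1503.02827.
\bibitem[IM]{IM} T. Ibarluc\'ia and J. Melleray, \emph{Dynamical simplices and minimal homeomorphisms}, arXiv:1511.09280.
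\bibitem[KR]{KR} D. A. Klain and G.-C. Rota, \emph{Introduction to geometric probability}, Cambridge University Press, 1997.
\bibitem[LL]{LL} A. J. Lazar and J. Lindenstrauss, \emph{Banach spaces whose duals are $L_1$ spaces and their representing matrices}, Acta Math. 126 (1971).
\bibitem[Me]{Mel} J. Melleray, \emph{Dynamical simplices and Fra\"iss\'e theory}, arXiv:1705.03648.
\bibitem[Sp]{Specker} E. Specker, \emph{Additive Gruppen von Folgen ganzer Zahlen}, Portugal. Math. 9 (1950).
\bibitem[We]{Weiss} B. Weiss, \emph{Minimal models for free actions}, Contemp. Math. 567 (2012).
\end{thebibliography}
\end{document}
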